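\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\PP{{\mathbb P}} \def\Qa{\overline{\mathbb Q}}
\def\e{\varepsilon} \def\cE{{\mathcal E}} \def\cO{{\mathcal O}}
\def\End{\operatorname{End}} \def\Lie{\operatorname{Lie}}
\def\dist{\operatorname{dist}} \def\dir{\operatorname{dir}}
\def\vol{\operatorname{vol}} \def\Tr{\operatorname{Tr}}
\def\geo{{\mathrm{geo}}} \def\d{\,\mathrm d}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title[Effective bounds for unlikely intersections]{Effective bounds for unlikely intersections in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

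\begin{abstract}
  Let $X$ be a subvariety of an abelian variety $A$ over $\Qa$. We prove that every atypical intersection of $X$ with an algebraic subgroup lies in an intersection, at least as atypical, of $X$ with a coset of \emph{bounded degree, height and field degree}. The bound is polynomial in the data of $X$ and $A$, with a computable exponent. In particular, if $X$ lies in no proper coset, one can compute a proper closed subset of $X$ containing its intersection with every algebraic subgroup of codimension greater than $\dim X$. There is no restriction on the dimension of $X$ or on its anomalous locus.

  The result implies the Zilber--Pink conjecture for abelian varieties. It is an effective form of that conjecture up to one relaxation: the cosets in the conclusion need not be torsion. Removing this relaxation would make the Mordell--Lang theorem effective.
\end{abstract}
\maketitle

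\section{Introduction}

\subsection{Complexity and defect}

Let $A\subset\PP^n$ be an abelian variety of dimension $g$ over $\Qa\subset\C$, embedded projectively normally by a symmetric line bundle $L$. We equip $V:=\Lie A(\C)$ with the Riemann form of $L$, and endomorphisms with the operator norm on $V$.

Subvarieties are closed, irreducible and, unless stated otherwise, defined over $\Qa$. The height $h(X)$ of a subvariety is the absolute logarithmic height of its Chow form. Let $T\ge2$. We say that $X$ has \emph{complexity} at most $T$ if $\deg X\le T$, $h(X)\le T$, and $X$ is defined over a number field of degree at most $T$. There are finitely many such subvarieties, and they can be listed.

The abelian variety $A$ has complexity at most $T$ if the graph of its group law does, and if $\End A$ has a $\Z$-basis of elements of norm at most $T$ defined over a field of degree at most $T$. For a principally polarized $A$ in a theta embedding of fixed level, one may take $T$ polynomial in the Faltings height and the degree of a field of definition \cite{pazuki,mw,gr}.

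Let $\langle X\rangle$ be the smallest torsion coset containing $X$, and $\dir X$ the abelian subvariety generated by $X-X$. The smallest coset containing $X$ is a translate of $\dir X$. The \emph{defect} and the \emph{geodesic defect} \cite{hp} are
\begin{equation}
  \delta(X):=\dim\langle X\rangle-\dim X,\qquad \delta_\geo(X):=\dim\dir X-\dim X.
\end{equation}
We call $X$ \emph{transverse} if $\dir X=A$. The union of the algebraic subgroups of codimension greater than $d$ is denoted $A^{[>d]}$.

\subsection{Main statement}

\begin{Thm}\label{thm:main}
  There is a constant $\kappa$, effectively computable from $n$, with the following property. Let $A$ and $X\subset A$ have complexity at most $T$. Then every subvariety $W\subset X$ is contained in a subvariety $Y\subset X$ of complexity at most $T^\kappa$ such that
  \begin{equation}\label{eq:main}
    \delta_\geo(Y)\le\delta(W).
  \end{equation}
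\end{Thm}

Recall that $Y\subset X$ is \emph{anomalous} if $\dim Y>0$ and $\delta_\geo(Y)<g-\dim X$. Taking $W$ to be a point, and enlarging $\kappa$, gives the following.

\begin{Cor}\label{cor:main}
  Let $A$ and $X$ have complexity at most $T$, and let $x\in X(\Qa)\cap A^{[>\dim X]}$.
  \begin{enumerate}
  \item The point $x$ lies in a proper coset of complexity at most $T^\kappa$.
  \item If $X$ is transverse, $x$ lies in a proper subvariety of $X$ of complexity at most $T^\kappa$.
  \item If $x$ lies in no anomalous subvariety, its height and degree are at most $T^\kappa$.
  \end{enumerate}
\end{Cor}

We derive Theorem~\ref{thm:main} from a statement which allows approximate relations with real coefficients. The algebra $\End A\otimes\R$ acts on $V$ and on $A(\Qa)\otimes\R$. On the latter space we use the N\'eron--Tate norm $|x|:=\hat h(x)^{1/2}$.

\begin{Def}\label{def:real}
  A \emph{real subgroup} is a complex subspace $S\subset V$ which is the image of an element of $\End A\otimes\R$. We write $p_S\in\End A\otimes\R$ for the orthogonal projector with kernel $S$, and put $\dist(x,S):=|p_Sx|$.
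\end{Def}

\begin{Thm}\label{thm:real}
  There is a constant $\kappa$, effectively computable from $n$, with the following property. Let $A$ and $X\subset A$ have complexity at most $T$. Let $x\in X(\Qa)$ and let $S$ be a real subgroup with $\dist(x,S)\le T^{-\kappa}$. Then $x$ lies in a subvariety $Y\subset X$ of complexity at most $T^\kappa$ such that $\delta_\geo(Y)\le\dim S$.
\end{Thm}

The case $S=0$ is an effective Bogomolov theorem of the kind proved by David and Philippon \cite{dp}. We do not work out a numerical value of $\kappa$.

\subsection{Motivation}

\subsubsection{The Zilber--Pink conjecture}

The conjecture of Zilber and Pink \cite{zilber,pink}, in the formulation of \cite{hp}, asks for a finite list of subvarieties $Y\subset X$ such that each $W\subset X$ lies in a member with $\delta(Y)\le\delta(W)$. It contains the Manin--Mumford and Mordell--Lang theorems. Habegger and Pila \cite{hp} proved it for curves. They also proved finiteness in Corollary~\ref{cor:main}(3), using point counting and the height bounds of Habegger and R\'emond \cite{habegger,remond}. These height bounds say nothing when anomalous subvarieties cover $X$, as happens for a product of curves. Barroero, Dill and K\"uhne \cite{bdk} recently treated the relations $y=kx$ on such a product, and a preprint of OpenAI \cite{oai} proves the conjecture for all abelian varieties over $\Qa$.

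Theorem~\ref{thm:main} implies the conjecture, despite the weaker defect in \eqref{eq:main}. Indeed, let $X$ be transverse of dimension $d$, let $\Gamma\subset A(\Qa)$ have finite rank $\rho$, and put $\Sigma:=X(\Qa)\cap(\Gamma+A^{[>d]})$. For $l>\rho g$ we have $\Sigma^l\subset X^l\cap(A^l)^{[>ld]}$. By Corollary~\ref{cor:main}(2), $\Sigma$ is not Zariski dense in $X$. This statement, for all $A$ and $X$, is equivalent to the conjecture \cite{pink,bd}.

\subsubsection{Questions of effectivity}

Our starting point is the paper \cite{noetherian}, in which Binyamini proved an effective Pila--Wilkie theorem with the aim of making results on unlikely intersections effective. For a fixed abelian variety his application is to Manin--Mumford, and polynomial bounds in related problems followed in \cite{foliations}. For subgroups of positive dimension, effective results were known under restrictions on the ambient variety or on the points. We mention \cite{cvv} for products of CM elliptic curves, the toric height bound of \cite{habegger:tori} outside the anomalous locus, and the degree bounds of \cite{ds} for points of bounded ramification.

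The proof in \cite{oai} gives no effective bound. A later announcement \cite{oai2} concerns all mixed Shimura varieties. We have not seen that manuscript; as reported, it bounds the sum of the degrees in the Zilber--Pink list by a recursive function of $\deg X$. A bound on degrees does not locate the subvarieties, just as a bound on the number of rational points of a curve does not locate the points. Theorem~\ref{thm:main} bounds heights as well, and its bounds are polynomial.

We do not bound the heights in the Zilber--Pink list itself. To see what that would involve, let $C$ be a curve of genus at least two in its Jacobian, and let the coordinates of $\gamma$ generate a group $\Gamma$. The list for $C\times\{\gamma\}$ must contain $(x,\gamma)$ for every $x\in C\cap\Gamma$. So \eqref{eq:main} with $\delta(Y)$ in place of $\delta_\geo(Y)$ would give an effective Mordell--Lang theorem.

\subsection{Sketch of the proof}

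The overall plan is that of \cite{oai}. One separates the coordinates of $x$ into height scales and forms a product with one factor per scale, repeating the slower coordinates in each faster factor. The large scales are treated by the method of Vojta and Faltings \cite{vojta,faltings}. On the bounded scale, positivity of Bogomolov type produces a small section, to which the product theorem is applied. This last mechanism also appears in \cite{bdk}. We use no results from \cite{oai,bdk}.

The argument of \cite{oai} takes limits along a hypothetical sequence of points. We have to work with a single point, and this requires three things.

\subsubsection{Rounding a real subgroup}

The intersection numbers attached to a real subgroup can be positive but arbitrarily small. We show that every real subgroup is very close to one for which the relevant numbers have polynomial lower bounds, after a quotient of polynomial degree. Compactness, used as in \cite{habegger,remond}, gives some bound. Quantifier elimination makes it polynomial.

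\subsubsection{A polynomial lower bound for heights}

We prove a Bogomolov inequality for line bundles with real coefficients on a product, uniformly in the weights of the factors. Following Ullmo and Zhang \cite{ullmo,zhang:bogomolov}, we compare two measures. Ours live on the square of the product, and their ratio is an explicit function of the angles between two tangent spaces. This makes their difference easy to bound from below.

\subsubsection{Finding the scales}

A single point has no canonical decomposition into scales. We start from a trivial decomposition. Each application of the two height arguments then proves the theorem, shrinks an auxiliary variety, or improves the decomposition. The number of steps is bounded in terms of $g$.

\subsection{Contents of this paper}

In~\secref{sec:prelim} we collect the closure properties of complexity. In~\secref{sec:tangent} we study tangent spaces of products and prove the rounding statement. In~\secref{sec:sections} we prove the lower bound for heights and apply the product theorem. These are combined in~\secref{sec:scales}, and the main theorems are proved in~\secref{sec:proofs}.

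\section{Subvarieties of moderate complexity}\label{sec:prelim}

From now on $A$ has complexity at most $T$. Implied constants are effectively computable from $n$. A quantity is \emph{moderate} if it is at most $T^{O(1)}$. An abelian subvariety or an endomorphism is moderate if its degree or norm is. Number fields are assumed to contain $\sqrt{-1}$ and a field of definition, of moderate degree, for $A$ and its endomorphisms.

\subsection{Closure properties}

A point of $Z$ is \emph{critical} for an endomorphism $\beta$ if it is singular, or if the differential of $\beta|_Z$ has less than its generic rank there. At a non-critical point the fiber has local dimension $\dim Z-\dim\beta Z$.

\begin{Lem}\label{lem:closure}
  Start with subvarieties of moderate degree and height at most $h$, defined over $K$. The following have moderate degree and height at most $T^{O(1)}(1+h)$, and are defined over an extension of $K$ of moderate degree:
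  \begin{enumerate}
  \item sums and components of intersections;
  \item images, components of preimages and components of critical loci, for a moderate endomorphism;
  \item the closure of the graph of the Gauss map.
  \end{enumerate}
  The degree bounds also hold for subvarieties over $\C$.
\end{Lem}
\begin{proof}
  Tate's construction shows that $h-\hat h$ is moderate in absolute value on $A(\Qa)$. The graph of a moderate endomorphism has moderate degree and canonical height zero, hence moderate height. At smooth points, tangent spaces are given by the Jacobian matrix of the equations derived from the Chow form. Each construction is therefore a bounded sequence of intersections and projections in projective spaces of bounded dimension. The geometric and arithmetic B\'ezout theorems apply \cite{bgs,dks}.
\end{proof}

For an abelian subvariety $B$, let $e_B\in\End A\otimes\Q$ be the orthogonal projector onto $B$. If $B$ is moderate, then $\nu e_B\in\End A$ for a moderate integer $\nu\ge1$ \cite[\S5.3]{bl}. Hence sums, orthogonal complements and connected intersections of moderate abelian subvarieties are moderate. If $Z$ has moderate degree then $\dir Z$, the sum of $g$ copies of $Z-Z$, is moderate.

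The Rosati involution $\dagger$ has bounded denominators. For $\beta\in\End A$, the same is then true of the characteristic polynomial of $\beta^\dagger\beta$ on homology. So the nonzero singular values of a moderate endomorphism are at least $T^{-O(1)}$.

\begin{Lem}\label{lem:locus}
  Let $x\in Z(\Qa)$, where $Z$ has moderate degree and is defined over a field $K$ of moderate degree. There is a subvariety $x\in Z'\subset Z$ with the same two properties and $h(Z')\le T^{O(1)}(1+h(x))$.
\end{Lem}
\begin{proof}
  Let $I$ be the space of forms of degree $\deg Z$ over $K$ that vanish at $x$. Its zero set contains $x$ and lies in $Z$. The space $I\otimes\Qa$ is defined by vanishing at the conjugates of $x$, and a moderate number of conjugates suffices. Its reduced echelon basis is therefore defined over $K$ and has height at most $T^{O(1)}(1+h(x))$. Take a component of the zero set through $x$.
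\end{proof}

\subsection{Real subgroups of powers}

We use Definition~\ref{def:real} also for $A^m$, always with $m\le g+1$. Put $\cE:=\End(A^m)\otimes\R$. The Rosati involution is the adjoint both for the Riemann form and for the N\'eron--Tate pairing. It follows that $|\varphi\xi|\le\|\varphi\|\,|\xi|$ for each real homomorphism $\varphi$. Since $p_{\varphi S}\,\varphi=p_{\varphi S}\,\varphi\, p_S$, we get
\begin{equation}\label{eq:dist}
  \dist(\varphi\xi,\varphi S)\le\|\varphi\|\dist(\xi,S).
\end{equation}
Enlarging $S$ does not increase the distance.

For a Hermitian operator $H$ on $V^m$, let $\omega_H$ be the invariant $(1,1)$-form attached to $\langle Hv,v\rangle$. We normalize so that $\omega_1$ represents the product polarization.

\section{Tangent spaces of products}\label{sec:tangent}

In this section $Z_1,\dots,Z_m\subset A$ are complex subvarieties of degree at most $T$. Put $P:=\prod Z_i$ and $N:=\dim P$. The tangent space $\Lambda_y\subset V^m$ at a smooth point $y\in P$ is the direct sum of the tangent spaces of the factors.

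\subsection{Saturation}

For a real subgroup $S\subset V^m$, let $P^\circ$ be the open set of smooth points where $\dim(\Lambda_y+S)$ is maximal. Define
\begin{equation}
  S^\flat:=\bigcap_{y\in P^\circ}(\Lambda_y+S).
\end{equation}
The next lemma is a form of Ax's theorem \cite{ax} for products, with a degree bound.

\begin{Lem}\label{lem:saturation}
  There are moderate abelian subvarieties $B_i\subset\dir Z_i$ such that $B:=\prod B_i$ satisfies
  \begin{equation}\label{eq:saturation}
    S^\flat=S+\Lie B,\qquad \Lambda_y\cap S^\flat=\Lambda_y\cap\Lie B\quad(y\in P^\circ).
  \end{equation}
  If $f$ is the generic fiber dimension of $P\to A^m/B$, then
  \begin{equation}\label{eq:saturation-dim}
    \dim S^\flat=\dim S+f-\dim(\Lambda_y\cap S)\quad(y\in P^\circ).
  \end{equation}
\end{Lem}
\begin{proof}
  Consider the morphism $\Gamma(y):=\Lambda_y+S=\Lambda_y+S^\flat$ from $P^\circ$ to a Grassmannian. The spaces $\Lambda_y\cap S^\flat$ have constant dimension on $P^\circ$. Let $u,v$ be local holomorphic vector fields on $P^\circ$, viewed as $V^m$-valued functions, with $v$ taking values in $S^\flat$. Then
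  \[
    \partial_vu=[v,u]+\partial_uv\in\Lambda_y+S^\flat.
  \]
  Thus $\Lambda_y\cap S^\flat\subset\ker\mathrm d\Gamma$.

  For general $y$, let $F$ be the closure of the component through $y$ of the fiber of $\Gamma$. It has moderate degree, and its tangent space at $y$ contains $\Lambda_y\cap S^\flat$. Put $B_i(y):=\dir\mathrm{pr}_iF$, which is moderate. By generic smoothness of the sum map, $\Lie B_i(y)$ is spanned by the tangent spaces of $\mathrm{pr}_iF$ at general points. Placed in the $i$-th factor, each of these lies in some $\Lambda_{y'}$ with $\Gamma(y')=\Gamma(y)$. Hence
  \[
    \Lambda_y\cap S^\flat\subset\bigoplus_i\Lie B_i(y)\subset\Gamma(y).
  \]
  There are finitely many abelian subvarieties of bounded degree, so one tuple $(B_i)$ occurs for a Zariski dense set of $y$. For this tuple both inclusions hold on all of $P^\circ$. In particular $\Lie B\subset S^\flat$, which gives the second equality in \eqref{eq:saturation}. The first follows because $S\subset S^\flat\subset\Lambda_y+S$ implies $S^\flat=S+(\Lambda_y\cap S^\flat)$. Finally $\dim(\Lambda_y\cap\Lie B)=f$, and \eqref{eq:saturation-dim} follows from $\Lambda_y+S=\Lambda_y+S^\flat$.
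\end{proof}

\subsection{Rounding}

Let $p\in\cE$ be an orthogonal projector, and let $r$ be its generic rank on $\Lambda_y$. Write $\Pi_y$ for the orthogonal projector of $V^m$ onto $p\Lambda_y$. Define a positive number, a probability measure on $P$ and an operator by
\begin{equation}\label{eq:mean}
  \vol(P,p):=\int_P\omega_p^r\omega_1^{N-r},\qquad
  \mu:=\frac{\omega_p^r\omega_1^{N-r}}{\vol(P,p)},\qquad
  \Pi(P,p):=\int_P\Pi_y\d\mu.
\end{equation}
A vector is fixed by $\Pi(P,p)$ exactly when it lies in $p\Lambda_y$ for almost all $y$. Therefore
\begin{equation}\label{eq:eigen}
  S^\flat=S\oplus\ker\bigl(1-\Pi(P,p_S)\bigr).
\end{equation}

\begin{Def}
  The pair $(P,p)$ is \emph{$w$-nondegenerate} if $r=N$, $\vol(P,p)\ge w$ and $\|\Pi(P,p)\|\le1-w$.
\end{Def}

\begin{Prop}\label{prop:round}
  For every integer $\kappa\ge1$ one can compute $\kappa'$ with the following property. For each real subgroup $S\subset V^m$ there are a number $w\in[T^{-\kappa'},T^{-1}]$, moderate abelian subvarieties $B_i\subset\dir Z_i$, and a real subgroup $S'\supset\bigoplus\Lie B_i$, as follows. Let $\beta_i:=\nu(1-e_{B_i})\in\End A$ with a common moderate $\nu$, and put $P':=\prod\beta_iZ_i$. Then
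  \begin{enumerate}
  \item $\dim S'\le\dim S+\dim P-\dim P'$;
  \item $(P',p_{S'})$ is $w^{O(1)}$-nondegenerate;
  \item $\dist(\xi,S')\le\dist(\xi,S)+w^\kappa|\xi|$ for all $\xi$.
  \end{enumerate}
  The implied constants do not depend on $\kappa$.
\end{Prop}
\begin{proof}
  For a real subgroup $S$ put
  \[
    w(S):=\min\bigl\{T^{-1},\ \vol(P,p_{S^\flat}),\ 1-\|\Pi(P,p_{S^\flat})\|\bigr\}.
  \]
  This is positive by \eqref{eq:eigen}, since $(S^\flat)^\flat=S^\flat$. We claim that it is a semialgebraic function of $p_S$, defined by a formula of bounded size and degree with moderate integer coefficients.

  Use a basis $(\varphi_j)$ of $\End(A^m)$ consisting of moderate elements. By Cramer's rule for the trace form, the structure constants of multiplication and of $\dagger$ have moderate numerators and denominators. The top intersection numbers on $P$ of the classes $\omega_{\varphi_j+\varphi_j^\dagger}$ are moderate integers. They determine $\vol(P,p)$ and $r$, which is the largest $j$ with $\int_P\omega_p^j\omega_1^{N-j}>0$.

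  If $r=0$ then $\Pi(P,p)=0$. Otherwise, for every Hermitian $H$, pointwise linear algebra gives
  \begin{equation}\label{eq:trace}
    \vol(P,p)\Tr\bigl(H\,\Pi(P,p)\bigr)=r\int_P\omega_{pHp}\,\omega_p^{r-1}\omega_1^{N-r}.
  \end{equation}
  The class $\omega_p^{r-1}\omega_1^{N-r}\cap[P]$ is a real combination of classes of curves. The class of a curve $C$ defines a morphism of Hodge structures $H^1\to H_1$. Composing with the polarization, we get $\int_C\omega_H=\Tr(H\Phi_C)$ for some $\Phi_C\in\cE$. Hence $\Pi(P,p)\in\cE$, and it is determined by \eqref{eq:trace} with $H\in\cE$. Together with \eqref{eq:eigen}, this proves the claim.

  The orthogonal projectors in $\cE$ form a compact set. It is covered by the open balls with centers $p_S$ and radii $w(S)^\kappa$. Taking a finite subcover, we see that the following holds for some $c>0$: for every $S$ there is $S^*$ with
  \begin{equation}\label{eq:cover}
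    w(S^*)\ge c,\qquad\|p_S-p_{S^*}\|<w(S^*)^\kappa.
  \end{equation}
  The set of such $c$ is a bounded interval with left endpoint $0$. By effective quantifier elimination \cite[Chapter~14]{bpr}, its right endpoint is a root of a nonzero integer polynomial whose coefficients are at most $T^{O_\kappa(1)}$ in absolute value. So \eqref{eq:cover} holds with $c=T^{-\kappa'}$ for a computable $\kappa'$.

  Given $S$, choose such an $S^*$. It has the same dimension as $S$. Put $w:=w(S^*)$ and $S':=(S^*)^\flat$, and take the $B_i$ from Lemma~\ref{lem:saturation} for $S^*$. Then (1) follows from \eqref{eq:saturation-dim}, and (3) from \eqref{eq:cover}. By \eqref{eq:saturation}, $p_{S'}$ is injective on the general tangent space of $P'$. Integrate along the fibers of $P\to P'$, whose general degree is moderate. This shows that $\Pi(P',p_{S'})=\Pi(P,p_{S'})$, and that $\vol(P,p_{S'})/\vol(P',p_{S'})$ is moderate. Hence (2) holds.
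\end{proof}

\section{Small sections on products}\label{sec:sections}

We keep the notation $P,N$, and now assume that the $Z_i$ are defined over a number field $K$. Sums $\sum_v$ over places are weighted by $[K_v:\Q_v]/[K:\Q]$, and arithmetic intersection numbers are normalized accordingly.

\subsection{Weights and canonical metrics}

Fix rational \emph{weights} $1\ge t_1\ge\dots\ge t_m>0$. We write $t$ for the corresponding diagonal element of $\cE$, and put $\tau:=\prod t_i^{2\dim Z_i}$.

For a symmetric $H\in\End(A^m)\otimes\Q$, let $\bar L_H$ be the restriction to $P$ of the symmetric $\Q$-line bundle with canonical adelic metric and height function $\langle Htx,tx\rangle$. Its curvature is $\omega_{tHt}$. It is linear in $H$, and nef when $H\ge0$. Intersection numbers extend to real $H$ by multilinearity. Since $t$ preserves each $\Lambda_y$, we have an identity of forms on $P$:
\begin{equation}\label{eq:scale}
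  \omega_{tH_1t}\cdots\omega_{tH_Nt}=\tau\,\omega_{H_1}\cdots\omega_{H_N}.
\end{equation}
Suppose that
\begin{equation}\label{eq:eta}
  t_i^2(1+h(Z_i))\le\eta\qquad(1\le i\le m).
\end{equation}
Intersection numbers of nef bundles are nonnegative, and $\bar L_1=\sum t_i^2\,\mathrm{pr}_i^*\bar L$. Hence for $0\le H_j\le1$,
\begin{equation}\label{eq:upper}
  0\le\bar L_{H_0}\cdots\bar L_{H_N}\le\bar L_1^{N+1}\le T^{O(1)}\eta\tau.
\end{equation}

For a section $s$ of $k\bar M$ put $\lambda(s):=\sum_v\log\sup\|s\|_v$. At a point where $s$ does not vanish, the $\bar M$-height is at least $-\lambda(s)/k$.

\begin{Thm}\label{thm:yz}
  Consider nef adelic $\Q$-line bundles on a projective variety of dimension $N$ over $K$.
  \begin{enumerate}
  \item If $\bar M=\bar M_1-\bar M_2$ and $M$ is big, then for large divisible $k$ there is a nonzero section $s$ of $k\bar M$ over $K$ with
    \[
      \frac{\lambda(s)}k\le-\frac{\bar M_1^{N+1}-(N+1)\bar M_1^N\bar M_2}{(N+1)\vol M}+o(1).
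    \]
  \item If $M_1$ is ample and $c>\bar M_1^{N+1}/M_1^N$, then the points of $\bar M_1$-height at most $c$ are Zariski dense.
  \end{enumerate}
\end{Thm}

Part (1) is Yuan's inequality \cite[Theorem~2.2]{yuan}, extended to adelic metrics by uniform approximation and combined with Minkowski's theorem. Part (2) is Zhang's inequality \cite[Theorem~1.10]{zhang:adelic}. We always let $k\to\infty$ with everything else fixed, so no uniformity in the $o(1)$ is needed.

\subsection{A lower bound for the height}

\begin{Prop}\label{prop:bogomolov}
  Suppose that $[K:\Q]\le T$ and that \eqref{eq:eta} holds with $\eta=T$. Suppose also that $t_1=1$, $\dim Z_1>0$ and $(P,p)$ is $T^{-1}$-nondegenerate. Then
  \[
    \alpha:=\bar L_p^{N+1}/L_p^N\ge T^{-O(1)}.
  \]
\end{Prop}
\begin{proof}
  \emph{A test function.} Let $\gamma(y)\subset V$ be the tangent space of $Z_1$ at $y_1$, also viewed as the first summand of $\Lambda_y$. The ratio $\omega_p^N/\omega_1^N$ is the product of the squared singular values of $p$ on $\Lambda_y$, so it is at most $\|p|_{\gamma(y)}\|^2$. Thus for some $c=T^{-O(1)}$, the set where $\|p|_{\gamma(y)}\|\ge c$ has $\mu$-measure at least $1/2$.

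  Cover the image of this set under $\gamma$ by a moderate number of balls in the Grassmannian, centered in the image, with radius a small constant times $c/T$. The preimage of one ball has measure at least $T^{-O(1)}$. In its center choose a unit vector $a$ with $|pa|\ge c$, and put $v:=pa/|pa|$. Whenever $\gamma(y)$ lies in the doubled ball, $\langle\Pi_yv,v\rangle\ge1-1/(2T)$.

  Choose a smooth $\chi\ge0$ supported in the doubled ball, of moderate $C^2$-norm, with $\int\chi\circ\gamma\d\mu=1$. Put $u:=\chi\circ\gamma-1$ and $D:=\int u(y)\Pi_y\d\mu$. Nondegeneracy gives $\langle Dv,v\rangle\ge1/(2T)$. Hence
  \begin{equation}\label{eq:test}
    \int u\d\mu=0,\qquad\int|u|\d\mu\le2,\qquad\Tr D^2\ge\frac1{4T^2}.
  \end{equation}

  \emph{Two measures.} For rational $0\le b\le1/2$ consider the operator
  \[
    H_b:=\begin{pmatrix}p&bp\\bp&p\end{pmatrix}.
  \]
  Let $\mu_b$ be the probability measure on $P\times P$ proportional to $\omega_{H_b}^{2N}$. Computing in orthonormal bases of $p\Lambda_y$ and $p\Lambda_{y'}$ gives
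  \[
    \omega_{H_b}^{2N}=\det(1-b^2\Pi_y\Pi_{y'})\,\omega_{H_0}^{2N}.
  \]
  The determinant lies between $(3/4)^N$ and $1$, and equals $1-b^2\Tr(\Pi_y\Pi_{y'})+O(b^4)$. Put $f(y,y'):=-u(y)u(y')$, and take $b$ comparable to a small constant times $1/T$. By \eqref{eq:test},
  \begin{equation}\label{eq:measures}
    \int f\d\mu_0=0,\qquad\int f\d\mu_b\ge b^2\Tr D^2-O(b^4)\ge T^{-O(1)}.
  \end{equation}

  \emph{Controlling the curvature of $f$.} Let $\tilde P$ be $P$ with $Z_1$ replaced by the closure of the graph of its Gauss map. Choose a $K$-basis of $V$ of moderate height. The corresponding invariant vector fields have equations of moderate height and are everywhere independent. By the arithmetic Nullstellensatz \cite{dks}, the Fubini--Study metric on $A(\C)$ is within a factor $\exp(T^{O(1)})$ of the flat metric making this basis orthonormal. The same holds for the Riemann form, which is the average of the translates of the Fubini--Study metric.

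  Metrize the Pl\"ucker bundle using this basis, except at the place given by $K\subset\C$, where we use the Riemann form. Rescale so that all heights are at least $1$. The resulting height differs from the Weil height by a moderate amount. Let $\bar G$ be the sum of the two pullbacks of this bundle to $\tilde P\times\tilde P$.

  Let $\cO(f)$ be the trivial bundle with $\|1\|=e^{-f}$ at the same place. There is a moderate integer $q$ such that both $q\bar G\pm\cO(f)$ are nef. Since $t_1=1$, the height of $Z_1$ is moderate, and so is that of the graph. Consequently
  \begin{equation}\label{eq:gauss}
    (\bar L_1+\bar G)^{2N+1}\le T^{O(1)}\tau^2\qquad\text{on }\tilde P\times\tilde P.
  \end{equation}

  \emph{Varying the metric.} Temporarily replace $p$, in the definitions of $H_b$, $\mu_b$ and $\alpha$, by a nearby rational positive definite element. For rational $0<\theta<1$, apply Theorem~\ref{thm:yz}(1) with
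  \[
    \bar M_1=\bar L_{H_b}+\theta(q\bar G+\cO(f)),\qquad\bar M_2=\theta q\bar G.
  \]
  Expand the numerator in powers of $\theta$. The constant term is nonnegative. By \eqref{eq:gauss}, the terms of order at least two are bounded by $\theta^2T^{O(1)}\tau^2$. By \eqref{eq:scale}, the volume is at least $T^{-O(1)}\tau^2$. So, outside a proper closed subset and up to an arbitrarily small error,
  \[
    h_{\bar L_{H_b}}+\theta h_{\cO(f)}\ge\frac{2\theta}{[K:\Q]}\int f\d\mu_b-\theta^2T^{O(1)}.
  \]
  The same holds with $(0,-f)$ in place of $(b,f)$. Add the two inequalities. We have $H_b\le2H_0$, and by Theorem~\ref{thm:yz}(2) the points of $\bar L_{H_0}$-height at most any given number above $2\alpha$ are dense. Therefore
  \[
    6\alpha\ge\frac{2\theta}{[K:\Q]}\int f\d(\mu_b-\mu_0)-\theta^2T^{O(1)}.
  \]
  By continuity this holds for $p$ itself. Now use \eqref{eq:measures} and choose $\theta=T^{-O(1)}$ small enough.
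\end{proof}

\subsection{The product theorem}

Consider a power series in $m$ blocks of variables. Its \emph{index} with respect to $(D_1,\dots,D_m)$ is the minimum of $\sum|\alpha_i|/D_i$ over its monomials $u_1^{\alpha_1}\cdots u_m^{\alpha_m}$. We use Faltings's product theorem \cite{faltings} in the following form, which is contained in the Corollary in \cite[\S1]{evertse}.

\begin{Thm}\label{thm:product}
  Let $F\ne0$ be a form of multidegree $(D_1,\dots,D_m)$ over $K$, on a product of projective spaces of total dimension $O(1)$. Suppose that $F$ has index at least $\iota\in(0,1/2]$ at $z$. Suppose also that all ratios $D_i/D_{i+1}$ exceed a suitable $\iota^{-O(1)}$. Then some $z_i$ lies in a proper subvariety of its factor which has degree at most $\iota^{-O(1)}$, is defined over an extension of $K$ of degree at most $\iota^{-O(1)}$, and has height at most $\iota^{-O(1)}(D_1+h(F))/D_i$.
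\end{Thm}

Factors of dimension zero may be dropped. The case of a single factor follows by adjoining a factor $\PP^1$ and multiplying $F$ by a linear form.

In the next statement there is no bound on $[K:\Q]$ or on the degree of $x$.

\begin{Prop}\label{prop:cut}
  Assume \eqref{eq:eta} with $\eta\le T$, and let $x\in P(\Qa)$ satisfy $|tx|\le T$. Let $H$ be rational and symmetric with $\|H\|\le2$, and let $\sigma\le T\eta$ be a real number with
  \begin{equation}\label{eq:gain}
    \langle Htx,tx\rangle+\sigma\le-1/T.
  \end{equation}
  Suppose that for large divisible $k$ there is a nonzero section $s$ of $k\bar L_H$ over $K$ with $\lambda(s)\le k\sigma$. Suppose finally that all ratios $t_i/t_{i+1}$ exceed a suitable $T^{O(1)}$.

  Then some $x_i$ lies in a proper subvariety $Z_i'\subset Z_i$ of moderate degree, defined over an extension of $K$ of moderate degree, with $t_i^2(1+h(Z_i'))\le T^{O(1)}\eta$.
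\end{Prop}
\begin{proof}
  \emph{Coordinates.} Put $d_i:=\dim Z_i$. For each $i$ make a linear change of coordinates with moderate integer entries, so that $X_{i0}(x_i)\ne0$ and $(X_{i0}:\dots:X_{id_i})$ defines a finite morphism $Z_i\to\PP^{d_i}$. Each remaining coordinate $X_{ij}$ satisfies on $Z_i$ an irreducible equation
  \[
    Q_{ij}(X_{i0},\dots,X_{id_i},X_{ij})=0.
  \]
  It is monic in $X_{ij}$, defined over $K$, of degree at most $T$ and of height at most $T^{O(1)}(1+h(Z_i))$. If some $\partial Q_{ij}/\partial X_{ij}$ vanishes at $x_i$, this form provides $Z_i'$. Otherwise $x_i$ is a smooth point, with local coordinates $u_i$ given by the functions $X_{ij}/X_{i0}$, $1\le j\le d_i$, centered at $x_i$.

  \emph{Polydiscs.} We now sum over the places of $K(x)$. The map $[2^l]$ is given on $A$ by a tuple $\Phi$ of forms of degree $4^l$ with no common zero. On the chart $X_{i0}=1$, Tate's construction gives
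  \[
    \bigl|\log\|X_{i0}\|_v+4^{-l}\log\max|\Phi|_v\bigr|\le4^{-l}c_v,
  \]
  where $\sum_vc_v$ is moderate and independent of $l$. We take $4^l$ moderate and sufficiently large. Then $\Phi$ has moderate height.

  By the implicit function theorem, the branch of $Z_i$ at $x_i$ is parametrized by a $v$-adic polydisc $|u_i|_v\le\rho_{iv}\le1$. We choose it so small that $\max|\Phi|_v$ is constant for finite $v$, and stays within a factor $2$ of its central value for infinite $v$. The admissible radius is bounded below by a monomial of moderate degree in the sizes of the coefficients, the coordinates of $x_i$, the numbers $\partial Q_{ij}/\partial X_{ij}(x_i)$ and a nonzero entry of $\Phi(x_i)$. At infinite places there is an additional factor $\exp(-T^{O(1)})$. Hence
  \begin{equation}\label{eq:radii}
    \sum_v\log(1/\rho_{iv})\le T^{O(1)}(1+h(Z_i)+h(x_i))\le T^{O(1)}t_i^{-2}.
  \end{equation}
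  By the choice of $l$, the oscillations of $\log\|X_{i0}\|_v$ on these polydiscs have sum at most $1/(6mT)$.

  \emph{Complementary sections.} The operator $t(3-H)t$ is positive definite. So it is a positive rational combination of finitely many $\varphi^\dagger\varphi$ with $\varphi\in\operatorname{Hom}(A^m,A)$, since these generate a dense subcone of the semipositive cone. By the four squares theorem, for divisible $k$ we can write
  \[
    k\bar L_{3-H}=\sum_{j=1}^J\varphi_j^*\bar L,
  \]
  with homomorphisms $\varphi_j$ depending on $k$ but with $J$ independent of $k$. For each $v$, let $s_v'$ be the product of the pullbacks of the original coordinates that are $v$-adically largest at the points $\varphi_j(x)$. Then $s_v'(x)\ne0$, and
  \[
    \sum_v\log\frac{\sup\|s'_v\|_v}{\|s'_v(x)\|_v}\le JT^{O(1)}=o(k).
  \]
  The product $ss_v'$ is a section of $\cO(D_1,\dots,D_m)$ on $P$, where $D_i:=3kt_i^2$.

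  \emph{The index.} Let $\iota$ be the index of $s$ at $x$ with respect to $(D_i)$, attained by the monomial $u^\alpha$. Its coefficient is a well-defined nonzero element $c_\alpha$ of the fiber of $kL_H$ at $x$, and $\sum_v\log\|c_\alpha\|_v=-k\langle Htx,tx\rangle$. Apply Cauchy's inequality to $ss_v'/\prod X_{i0}^{D_i}$ on the polydisc, and sum over $v$. Using \eqref{eq:radii} we obtain
  \[
    -k\langle Htx,tx\rangle\le k\sigma+\frac k{2T}+T^{O(1)}\sum_i\frac{|\alpha_i|}{t_i^2}+o(k).
  \]
  The last sum equals $3k\iota$. By \eqref{eq:gain}, $\iota\ge T^{-O(1)}$ for large $k$.

  \emph{The norm.} Fix one of the sections $s_v'$ and call it $s'$; it is defined over $K$. Let $F$ be the norm of $ss'$ under the finite map $P\to\prod\PP^{d_i}$, whose degree $\Delta$ is moderate. Then $F$ is a nonzero form over $K$ of multidegree $(\Delta D_i)$. Its pullback to $P$ is divisible by $s$, so its index at the image of $x$ is at least $\iota/\Delta$.

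  At every place the coefficients of $F$ are bounded by its supremum on the unit polydisc. There the monic equations $Q_{ij}$ bound the remaining coordinates. Thus
  \[
    h(F)\le\Delta\Bigl(k\sigma+T^{O(1)}\sum_iD_i(1+h(Z_i))\Bigr)+o(k)\le kT^{O(1)}\eta.
  \]
  Also $D_1\le3k\eta$. Theorem~\ref{thm:product} gives a proper subvariety of some $\PP^{d_i}$, of height at most $T^{O(1)}\eta/t_i^2$. Take for $Z_i'$ a component of its preimage through $x_i$.
\end{proof}

\section{Points near real subgroups of a product}\label{sec:scales}

We apply Proposition~\ref{prop:cut} in two ways. On the bounded scale, \eqref{eq:gain} holds because $\sigma$ is negative, and we keep track of fields of definition. On the large scales it holds because $\langle Htx,tx\rangle$ is negative, and we keep track of heights.

\subsection{The bounded scale}

Here the factors are numbered from $0$.

\begin{Prop}\label{prop:bounded}
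  For every $\kappa_1$ one can compute $\kappa_2$ with the following property. Let $Z_0,\dots,Z_m\subset A$ have degree at most $T$ and be defined over a field of degree at most $T$. Let $x_i\in Z_i(\Qa)$, and let $S$ be a real subgroup. Suppose that $t_0=1$ and
  \[
    |tx|\le T,\quad t_i^2(1+h(Z_i))\le T,\quad t_{i+1}/t_i\le T^{-\kappa_2},\quad\dist(tx,S)\le T^{-\kappa_2}.
  \]
  Then one of the following holds.
  \begin{enumerate}
  \item Some $x_i$ lies in a proper subvariety of $Z_i$ whose degree and field degree are at most $T^{\kappa_2}$.
  \item There are abelian subvarieties $B_i\subset\dir Z_i$ with $B_0=\dir Z_0$, and a real subgroup $S'\supset\bigoplus\Lie B_i$, such that
    \[
      \dim S'\le\dim S+\sum_if_i,\qquad\dist(tx,S')\le T^{-\kappa_1}.
    \]
    Here $f_i$ is the generic fiber dimension of $Z_i\to A/B_i$. The $B_i$ are moderate, with exponent independent of $\kappa_1$.
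  \end{enumerate}
\end{Prop}
\begin{proof}
  Apply Proposition~\ref{prop:round} with a large $\kappa\ge\kappa_1+2$, and take $\kappa_2\ge\kappa\kappa'$. Then $\dist(tx,S')\le w^{\kappa-2}$. If $\beta_0Z_0$ is a point, (2) holds.

  Otherwise put $p:=p_{S'}$ and $x':=(\beta_ix_i)\in P'$. Choose $U=w^{-O(1)}$ so that $P'$ satisfies the hypotheses of Proposition~\ref{prop:bogomolov} with $U$ in place of $T$. Let $H$ be rational, positive definite and sufficiently close to $p$. By that proposition and Theorem~\ref{thm:yz}(1), there are sections of $k\bar L_H$ on $P'$ with $\lambda(s)\le k\sigma$, where $\sigma=-U^{-O(1)}$. The exponent does not depend on $\kappa$.

  On the other hand $|ptx'|=\nu\dist(tx,S')\le\nu w^{\kappa-2}$. For $\kappa$ large enough we therefore have $\langle Htx',tx'\rangle\le-\sigma/2$. After increasing $\kappa_2$, Proposition~\ref{prop:cut} applies to $P'$ with $U^{O(1)}$ in place of $T$. Pulling the resulting subvariety back to $Z_i$ gives (1).
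\end{proof}

\subsection{The large scales}

\begin{Prop}\label{prop:large}
  For every $\kappa_1\ge1$ one can compute $\kappa_2$ with the following property. Let $G_1,\dots,G_m$ be abelian subvarieties of $A$, and let $F_i\subset G_i$ be subvarieties of degree at most $T$. Let $x_i\in F_i(\Qa)$, and let $S$ be a real subgroup with
  \begin{equation}\label{eq:excess}
    \dim S+\sum_i\dim F_i<\sum_i\dim G_i.
  \end{equation}
  Suppose that, for some $\e\le T^{-\kappa_2}$,
  \[
    |tx|\le T,\quad t_i^2(1+h(F_i))\le\e,\quad t_{i+1}/t_i\le\e,\quad\dist(tx,S)\le\e.
  \]
  Then there are $U\in[T,T^{\kappa_2}]$, an index $i$ and $\beta\in\End A$ such that
  \[
    \|\beta\|\le U,\qquad\beta G_i\ne0,\qquad|t_i\beta x_i|\le U^{-\kappa_1}.
  \]
\end{Prop}
\begin{proof}
  We use induction on $\sum\dim F_i$. Apply Proposition~\ref{prop:round} to $\prod F_i$, with $\kappa$ large in terms of $\kappa_1$, and take $\kappa_2\ge\kappa\kappa'$. By part (1) of that proposition and \eqref{eq:excess}, some $B_i$ is a proper subvariety of $G_i$. For this $i$ we have $\beta_iG_i\ne0$.

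  Put $p:=p_{S'}$, $\xi:=(t_i\beta_ix_i)$ and $N:=\dim P'$. Choose $U=w^{-O(1)}\ge T$ bounding $\nu$, $|\xi|$ and the degrees of the factors of $P'$, such that $(P',p)$ is $U^{-1}$-nondegenerate and \eqref{eq:eta} holds on $P'$ with $\eta=U\e$. If $|\xi|\le U^{-\kappa_1}$ we are done. This is so when $N=0$, because then $|\xi|^2\le U^{O(1)}\e$. In particular the base of the induction holds.

  Suppose that $|\xi|>U^{-\kappa_1}$. Let $p'$ be rational, positive definite and sufficiently close to $p$. By Siu's inequality and \eqref{eq:scale}, there is a rational $c=U^{-O(1)}$ such that $H:=p'-c$ satisfies
  \[
    \vol L_H\ge L_{p'}^N-NcL_{p'}^{N-1}L_1\ge\frac\tau{2U}.
  \]
  By Theorem~\ref{thm:yz}(1) and \eqref{eq:upper}, there are sections of $k\bar L_H$ with $\lambda(s)\le kU^{O(1)}\e$. Since $|p\xi|\le\nu w^{\kappa-2}$ and $\kappa$ is large,
  \[
    \langle H\xi,\xi\rangle\le-\tfrac12cU^{-2\kappa_1}.
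  \]
  For $\kappa_2$ large, Proposition~\ref{prop:cut} applies with $U^{O(\kappa_1)}$ in place of $T$. Pulling back, we replace one $F_j$ by a proper subvariety through $x_j$. The new data satisfy our hypotheses with $T$ replaced by some $T'=U^{O(\kappa_1)}$, and $\e$ by $T'\e$. As $U\le T^{O(\kappa')}$, the inductive hypothesis finishes the proof once $\kappa_2$ is large enough.
\end{proof}

\section{Unlikely intersections}\label{sec:proofs}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:real}. Both rest on the following statement.

\begin{Prop}\label{prop:step}
  There is a computable $\kappa$ with the following property. Let $X$ have complexity at most $T$, let $x\in X(\Qa)$, and let $S$ be a real subgroup with $\dim S<\delta_\geo(X)$ and $\dist(x,S)\le T^{-\kappa}$. Then $x$ lies in a proper subvariety of $X$ of complexity at most $T^\kappa$.
\end{Prop}

\subsection{Induction over the scales}

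Put $G:=\dir X$ and $d:=\dim X$. A moderate integral multiple of $e_G$ is finite on $X$. Applying it to $X$, $x$ and $S$, and raising $T$ to a bounded power, we may assume that
\begin{equation}\label{eq:standing}
  X\subset G=\dir X,\qquad\dim S+d<\dim G.
\end{equation}

\begin{Def}
  A \emph{stage} consists of a subvariety $x\in Z\subset X$ and mutually orthogonal abelian subvarieties $E_0,\dots,E_m$ with sum $G$, where $E_i\ne0$ for $i\ge1$. Put
  \[
    A_i:=E_0+\dots+E_i,\qquad a_i:=|e_{A_i}x|.
  \]
  The stage has \emph{level} $(T,\e)$ if the degrees of $Z$ and the $E_i$, the field degree of $Z$, and $a_0$ are at most $T$, and
  \[
    1+a_{i-1}\le\e a_i\qquad(1\le i\le m).
  \]
  Its \emph{rank} is $d-\dim Z+\sum_i2^{\dim A_i}$.
\end{Def}

\begin{Lem}\label{lem:induction}
  For each $j\ge0$ one can compute $\kappa(j)$ with the following property. Let $X$ have complexity at most $T$ and satisfy \eqref{eq:standing}. Suppose that $\dist(x,S)\le\e\le T^{-\kappa(j)}$, and that there is a stage of level $(T,\e)$ and rank at least $j$. Then $x$ lies in a proper subvariety of $X$ of complexity at most $T^{\kappa(j)}$.
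\end{Lem}
\begin{proof}
  The rank is at most $g+2^{g+1}$, so we may use descending induction on $j$. Put $\kappa:=\kappa(j+1)$. The exponents are chosen in the following order: those of Proposition~\ref{prop:large}, in terms of $\kappa$; then those of Proposition~\ref{prop:bounded}; and last $\kappa(j)$.

  Let $\alpha_i:=\nu e_{A_i}\in\End A$, with a common moderate $\nu$. Put
  \[
    X_i:=\alpha_iX,\qquad Z_i:=\alpha_iZ,\qquad x_i:=\alpha_ix,\qquad d_i:=\dim X_i.
  \]

  \emph{Step 1: the heights of the $Z_i$.} Suppose that some $x_i$ lies in a proper subvariety of $Z_i$, with degree and field degree bounded by a power of $T$ chosen before $\kappa(j)$. Pulling back, we can shrink $Z$. This increases the rank, and we finish by induction. So we assume that this does not occur.

  Lemma~\ref{lem:locus} then gives $h(Z_i)\le T^{O(1)}(1+a_i^2)$. In particular $Z_0$ has moderate complexity. If $Z_0\ne X_0$, a component of $X\cap\alpha_0^{-1}Z_0$ proves the lemma. We therefore assume that $Z_0=X_0$, so that $\dir Z_0=E_0$.

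  \emph{Step 2: the bounded scale.} Take $t_0:=1$ and $t_i:=1/\lceil a_i\rceil$ for $i\ge1$. Then $t_{i+1}/t_i\le\e$, and $\xi:=(t_ix_i)_{i\ge0}$ has moderate norm. Let $\psi:=(\nu t_ie_{E_i})_{i\ge0}$, a real homomorphism from $A$ to $A^{m+1}$ of norm at most $\nu$. The nonzero coordinates of $\xi-\psi x$ have norms $\nu t_ia_{i-1}\le\nu\e$. By \eqref{eq:dist},
  \[
    \dist(\xi,\psi S)\le T^{O(1)}\e.
  \]
  Apply Proposition~\ref{prop:bounded} to the $Z_i$ and $\psi S$. Its first alternative was excluded in Step~1. We obtain moderate $B_i\subset A_i$ with $B_0=E_0$, and a real subgroup $S'\supset\bigoplus\Lie B_i$ with
  \begin{equation}\label{eq:Sprime}
    \dim S'\le\dim S+d_0+\sum_{i\ge1}f_i.
  \end{equation}
  The distance $\dist(\xi,S')$ is at most any prescribed negative power of $T$.

  \emph{Step 3: passing to fibers.} For $i\ge1$, let $G_i$ be the orthogonal complement of $B_i$ in $B_i+E_i$. Let $\beta_i,\gamma_i,\pi_i$ be moderate integral multiples of the projectors onto $B_i^\perp$, $(B_i+E_i)^\perp$ and $G_i$. We may assume that $x_i$ is not critical for $\beta_i$ on $X_i$, and that $\beta_ix_i$ is not critical for $\gamma_i$ on $\beta_iX_i$. Otherwise Lemma~\ref{lem:closure} gives the required subvariety of $X$. Comparing the fibers of $Z_i$ and $X_i$ through $x_i$, we get
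  \begin{equation}\label{eq:fi}
    f_i\le d_i-\dim\beta_iX_i.
  \end{equation}

  Take the component through $\beta_ix_i$ of the fiber of $\gamma_i$ on $\beta_iX_i$, and let $F_i\subset G_i$ be its image under $\pi_i$. It contains $y_i:=\pi_i\beta_ix_i$, has moderate degree, and satisfies
  \begin{equation}\label{eq:Fi}
    \dim F_i\le\dim\beta_iX_i-\dim\gamma_iX_i.
  \end{equation}
  Since $\gamma_i$ kills $E_i$, we have $\gamma_ix_i=\gamma_ix_{i-1}$. Thus $h(F_i)\le T^{O(1)}(1+a_{i-1}^2)$, and so $t_i^2(1+h(F_i))\le T^{O(1)}\e$.

  Let $S''$ be the image of $S'$ under the map that drops the $0$-th factor and applies $\pi_i\beta_i$ to the others. This map kills $\bigoplus\Lie B_i$. By \eqref{eq:Sprime}, \eqref{eq:fi} and \eqref{eq:Fi},
  \[
    \dim S''+\sum_{i\ge1}\dim F_i\le\dim S+d_0-\dim E_0+\sum_{i\ge1}(d_i-\dim\gamma_iX_i-\dim B_i).
  \]
  Moreover
  \[
    \dim\gamma_iX_i+\dim B_i+\dim G_i=\dim(X_i+B_i+E_i)\ge\dim(X_i+E_i)=d_{i-1}+\dim E_i.
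  \]
  Substituting, the sum telescopes. By \eqref{eq:standing},
  \[
    \dim S''+\sum_{i\ge1}\dim F_i\le\dim S+d-\dim G+\sum_{i\ge1}\dim G_i<\sum_{i\ge1}\dim G_i.
  \]
  In particular $m\ge1$.

  \emph{Step 4: the large scales.} By \eqref{eq:dist}, the distance from $(t_iy_i)_{i\ge1}$ to $S''$ is at most $T^{O(1)}\dist(\xi,S')$. The implied constants in Step~3 are independent of the exponents being chosen. So Proposition~\ref{prop:large} applies, with $\kappa_1$ as large as we wish in terms of $\kappa$. It gives $U$, an index $i\ge1$ and an endomorphism $\beta$.

  The endomorphism $\varphi:=\beta\pi_i\beta_i(\alpha_i-\alpha_{i-1})$ has norm at most $U^{O(1)}$ and vanishes on $E_i^\perp$. It is nonzero because $\pi_i\beta_iE_i=G_i$. Furthermore
  \[
    |\varphi x|\le|\beta y_i|+U^{O(1)}a_{i-1}\le U^{O(1)-\kappa_1}a_i,
  \]
  since we may assume $\e\le U^{-\kappa_1}$. Let $E'\subset E_i$ be the orthogonal complement of the connected kernel of $\varphi$. It is nonzero. Put $a':=|e_{A_{i-1}+E'}\,x|$. The lower bound for the nonzero singular values of $\varphi$ gives $|e_{E'}x|\le U^{O(1)}|\varphi x|$, and hence
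  \[
    1+a'\le\e'a_i,\qquad\e':=U^{O(1)-\kappa_1}\ge\e.
  \]
  In particular $E'\ne E_i$.

  \emph{Step 5: a new stage.} Let $E''$ be the orthogonal complement of $E'$ in $E_i$. Let $T'=U^{O(1)}\ge T$ bound the degrees of $E'$, $E''$ and $E_{i-1}+E'$, and put $T'':=2(T')^{\kappa+1}$. We choose $\kappa_1$ so that $\e'\le(T'')^{-\kappa}$.

  If $i\ge2$, or if $i=1$ and $a'\le T''$, replace $E_{i-1},E_i$ by $E_{i-1}+E',E''$. This is a stage of level $(T'',\e')$. If $i=1$ and $a'>T''$, replace $E_1$ by the two terms $E',E''$. Since $1+a_0\le(T')^{-\kappa}a'$, this is a stage of level $(T',(T')^{-\kappa})$.

  In both cases the rank has increased, and the inductive hypothesis applies. As $U$ is bounded by a power of $T$ chosen before $\kappa(j)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
  Assume \eqref{eq:standing} and $\deg G\le T$, and take $Z=X$. If $|x|\ge T^{\kappa(0)}$, then $E_0=0$, $E_1=G$ is a stage of level $(T,T^{-\kappa(0)})$. Otherwise $m=0$, $E_0=G$ is a stage of level $(T^{\kappa(0)},\e)$ for every $\e$. In either case Lemma~\ref{lem:induction} applies when $\dist(x,S)\le T^{-\kappa(0)^2}$.
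\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
  If $\delta_\geo(X)\le\dim S$, take $Y=X$. Otherwise replace $X$ by the subvariety given by Proposition~\ref{prop:step}, and repeat. There are at most $g$ repetitions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By the same iteration, it suffices to show that if $\delta(W)<\delta_\geo(X)$, then $W$ lies in a proper subvariety of $X$ of moderate complexity. Put $S:=\Lie\dir\langle W\rangle$.

  We first find a subvariety $W\subset P\subset X$ of moderate degree such that $W$ meets the open set $P^\circ$ attached to $S$ in~\secref{sec:tangent}. Start with $P=X$. As long as $W$ misses $P^\circ$, replace $P$ by a component of $P\setminus P^\circ$ containing $W$. This complement is cut out by Jacobian minors of moderate degree. No bound on the height of $P$ is needed.

  Lemma~\ref{lem:saturation}, with $m=1$, gives a moderate $B\subset\dir X$. Let $\beta$ be a moderate integral multiple of $1-e_B$. If $W$ lies in the critical locus of $\beta$ on $X$, we are done by Lemma~\ref{lem:closure}. Otherwise the fiber dimension $f$ in Lemma~\ref{lem:saturation} is at most $\dim X-\dim\beta X$. At a general $y\in W$, the space $\Lambda_y\cap S$ contains the tangent space of $W$. By \eqref{eq:saturation-dim},
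  \begin{align*}
    \dim\beta S=\dim S^\flat-\dim B&\le\delta(W)+\dim X-\dim\beta X-\dim B\\
    &<\dim\dir X-\dim B-\dim\beta X=\delta_\geo(\beta X).
  \end{align*}
  Every algebraic point of $\beta W$ has distance zero from $\beta S$. By Proposition~\ref{prop:step}, each lies in one of finitely many proper subvarieties of $\beta X$ of moderate complexity. Being irreducible, $\beta W$ lies in one of them. A component of its preimage in $X$ contains $W$, as required.
\end{proof}

\end{document}
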